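# The Coulomb quantum Hall Hamiltonian on a thin torus is gapped at every filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study electrons in the lowest Landau level on a torus, with the full, untruncated Coulomb interaction. One circumference is fixed and smaller than an absolute constant. The other circumference and the number of electrons are arbitrary. We prove that at every filling $p/q$ the ground state is exactly $q$-fold degenerate, has Hall conductance $p/q$, and lies below a gap of order $q^{-2}$, uniformly in the system size. If the interaction is screened by a gate, however distant, the density in the thermodynamic limit is a complete devil's staircase as a function of the chemical potential. For large $q$ the off-diagonal terms are much larger than the gap, so this is a small-divisor problem. We solve it with a KAM theorem for dipole-conserving quantum perturbations of convex lattice gases.

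## 1. Introduction

### The model

The magnetic length and the Coulomb coupling are set to one. The torus has sides $2\pi/\kappa$ and $\kappa L$. Its lowest Landau level has orbitals indexed by $\Lambda=\mathbb Z/L\mathbb Z$, with fermion operators $c_x$ and $n_x=c_x^*c_x$. On the $N$-particle space, the projected interaction is

$$
H=\frac1{4\pi L}\sum_{(j,l)\in\mathbb Z^2}\hat v(|k_{jl}|)\,e^{-|k_{jl}|^2/2}\,(\mathcal R_{jl}^*\mathcal R_{jl}-N),\tag{1.1}
$$

where

$$
k_{jl}=\Big(\kappa j,\frac{2\pi l}{\kappa L}\Big),\qquad \mathcal R_{jl}=\sum_xe^{2\pi ilx/L}c^*_{x+j}c_x,\qquad \hat v(k)=\frac{2\pi}{k}(1-e^{-2dk}).
$$

Here $d\in[1,\infty]$ is the distance to a metallic gate. The case $d=\infty$ is the bare Coulomb interaction: then $\hat v(k)=2\pi/k$ and the term $(0,0)$ is omitted. The operator $H$ commutes with the magnetic translations $\mathsf S:c_x\mapsto c_{x+1}$ and $\mathsf C=\exp(2\pi i\sum_xxn_x/L)$.

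Let $H_{\rm cl}$ be the part of (1.1) with $j=0$. It is the classical electrostatic energy of the occupation numbers. Write $\rho=N/L=p/q$ in lowest terms. For large $\kappa$, the ground states of $H_{\rm cl}$ are the $q$ *Tao–Thouless states* $\Omega_a$, in which

$$
n_x=\lfloor(p(x+1)+a)/q\rfloor-\lfloor(px+a)/q\rfloor,\qquad a\in\mathbb Z/q\mathbb Z .
$$

### Previous results

Hubbard [Hu] and Pokrovsky–Uimin [PU] found the ground states of convex lattice gases. Bak–Bruinsma [BB] and Aubry [Au] found their complete devil's staircase. Following [TT], Bergholtz and Karlhede [BK] described the quantum Hall hierarchy through these states, and Rotondo et al. [RMRG] proposed a devil's staircase of Hall plateaux. Both works discard the off-diagonal terms of $H$.

For the full operator (1.1), the best previous result is due to Shi and Xue [SX, Theorem 1.5]. For $d=\infty$ they obtain the degeneracy, a gap and the Chern number under the condition $Lq^2\le e^{2\kappa^2}/4\pi$. At a given circumference this covers finitely many systems.

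Gaps uniform in the size are known for the $V_1$ pseudopotential, which has explicit zero-energy ground states at fillings up to $1/3$. Truncated versions were treated in [NWY, WY], and the full operator on a thin torus in [SX]. The sphere was settled in [OA1]; see also [SK], and [OA2] for weak one-body perturbations. To my knowledge, no size-independent gap was known for the Coulomb interaction at any fractional filling, in any geometry.

General stability theorems such as [BHM, DFFR, NSY, LL] do not apply to (1.1). They require summable interactions, whereas the bare Coulomb interaction between orbitals is logarithmic. They also require a perturbation that is small compared with the gap, and at fixed $\kappa$ this fails for all but finitely many $q$. Ordinary hopping is in fact expected to melt all but finitely many steps of the staircase [BPCS].

### New results

Put $\lambda=2d/\kappa$ and

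$$
J=\frac\kappa\pi\Big(\frac\lambda{1+\lambda}\Big)^2,\qquad F(r)=\frac{(1+\lambda)^2}{(1+r)^2(1+\lambda+r)^2}.\tag{1.2}
$$

For $d=\infty$ this means $J=\kappa/\pi$ and $F(r)=(1+r)^{-2}$. Let $E$ and $E_{\rm cl}$ be the ground energies of $H$ and $H_{\rm cl}$. For $\varphi:\Lambda\to\mathbb R$, write $N(\varphi)=\sum_x\varphi_xn_x$ and $\Delta^2\varphi_x=\varphi_{x+1}-2\varphi_x+\varphi_{x-1}$.

**Theorem 1.** *There are absolute constants $\kappa_0,c,C>0$ with the following property. Let $\kappa\ge\kappa_0$, $1\le d\le\infty$, $L\ge4$ and $0<N<L$, and put $\varepsilon=e^{-\kappa^2/8}$. There is a unitary $U$, commuting with $\mathsf S$ and $\mathsf C$, such that*

$$
(1-\varepsilon)(H_{\rm cl}-E_{\rm cl})\le UHU^*-E\le(1+\varepsilon)(H_{\rm cl}-E_{\rm cl}),\tag{1.3}
$$

$$
\|UN(\varphi)U^*-N(\varphi)\|\le\varepsilon\sum_x|\Delta^2\varphi_x|\quad\text{for all }\varphi.\tag{1.4}
$$

*In particular, every excitation energy of $H$ is within a factor $1\pm\varepsilon$ of the corresponding classical one. Moreover:*

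*(a) The ground space has dimension exactly $q$ and is spanned by the vectors $U^*\Omega_a$. The gap above it is at least $cJF(q)$, and at most $CJF(q)$ if $L\ge2q$. For the bare Coulomb interaction these bounds are of order $\kappa/q^2$.*

*(b) Over the torus of boundary phases, the ground spaces form a bundle of rank $q$ and Chern number $p$. Thus the Hall conductance in the sense of [NTW] is $p/q$.*

*(c) Quasiparticles have sharp fractional charge. Suppose $q'N-p'L=\pm1$ with integers $p'$ and $q'\ge1$, and define the smeared excess charge relative to filling $p'/q'$ by*

$$
Q(\varphi)=\frac1{q'}\sum_x\varphi_x\,(n_x+\dots+n_{x+q'-1}-p').
$$

*For each $a$ there is a site $x_a$ such that $\|(Q(\varphi)\mp1/q')U^*\Omega_a\|\le4\varepsilon/R$ whenever $\varphi$ is the tent function of height one and integer half-width $R\le L/2$ centred at $x_a$.*

**Theorem 2.** *Let $\kappa\ge\kappa_0$ and $1\le d<\infty$. As $L\to\infty$ and $N/L\to\rho$, the energies $E/L$ and $E_{\rm cl}/L$ converge to convex functions $e(\rho)$ and $e_{\rm cl}(\rho)$. As measures on $(0,1)$,*

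$$
(1-\varepsilon)\,e_{\rm cl}''\le e''\le(1+\varepsilon)\,e_{\rm cl}''.
$$

*Consequently the density minimizing $e(\rho)-\zeta\rho$ is a complete devil's staircase in the chemical potential $\zeta$. It is continuous, it has a plateau at every rational value, and the plateaux cover almost every $\zeta$. For each rational in $(0,1)$, the plateau width is within a factor $1\pm\varepsilon$ of its classical value.*

The threshold $\kappa_0$ is the same for all sizes, fillings and gate distances. We do not compute it, and we make no claim about wide tori. Theorem 2 assumes $d<\infty$ because for $d=\infty$ the classical widths (8.1) are already infinite.

### Method

Both results follow from a general stability theorem, Theorem 3 below. As in [BHM, DS], we conjugate repeatedly until the perturbation is bounded relative to the classical energy. Three observations make this work uniformly in $q$.

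1. The height functions of the classical ground states are ordered, as in Aubry–Mather theory. A dipole-conserving move raises the height somewhere and lowers it elsewhere. It therefore costs at least an inverse power of its own length, whatever the value of $q$.
2. On the ground states, every local observable equals an affine function of the heights, and the translation average of such a function is constant. This cancels the energy shifts that would otherwise overwhelm the gap.
3. Dipole conservation gains one power of decay in the interaction of a move with distant charges.

## 2. Heights and moves

Sections 2–6 concern a general lattice gas with $L\ge4$ and $0<N<L$. We write $|x-y|$ for the distance in $\Lambda$.

Fix $\alpha\ge2$ and $C_0\ge1$. Let $F$ be any function on $[0,\infty)$ such that $F(0)=1$, $(1+r)^2F(r)$ is nonincreasing, and $(1+r)^\alpha F(r)$ is nondecreasing. Put $F_1(r)=F(r)/(1+r)$. **Constants $c,C$ in these sections depend only on $\alpha$ and $C_0$.** We have

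$$
(1+r)^{-\alpha}\le F(r)\le(1+r)^{-2},\qquad F(r/n)\le n^\alpha F(r)\ \ (n\ge1),\qquad \sum_{r\in\mathbb Z,\ r\ge R}F_1(r)\le CF(R).\tag{2.1}
$$

Let $b$ be an even function on $\Lambda\setminus\{0\}$ satisfying, wherever the terms are defined,

$$
C_0^{-1}F(|r|)\le b(r)\le C_0F(|r|),\qquad |b(r+1)-b(r)|\le C_0F_1(|r|).\tag{2.2}
$$

A *configuration* is a function $u:\Lambda\to\mathbb R$, modulo constants, such that

$$
n_x=u_{x+1}-u_x+\rho\in\{0,1\}\quad\text{for all }x.
$$

Configurations label the occupation basis $|u\rangle$ of the $N$-particle space, and functions of $u$ are regarded as diagonal operators. Each configuration has a representative with $u_x\in\mathbb Z-\rho x$. We write $\operatorname{osc}_Xu=\max_Xu-\min_Xu$. The classical energy is

$$
D(u)=\frac14\sum_{x\ne y}b(x-y)(u_x-u_y)^2,\qquad \mathcal E=D-\min D,
$$

where the minimum is over configurations.

The state $\Omega_a$ has height $u^a_x=\lfloor(px+a)/q\rfloor-\rho x$. This is the unique element of $\mathbb Z-\rho x$ in $(a/q-1,a/q]$. We call the $u^a$ *ground states*. They are $q$-periodic and satisfy

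$$
u^{a+1}=u^a+\mathbf 1_{Z_a},\qquad Z_a=\{x:px+a+1\equiv0\bmod q\}.
$$

The sets $Z_0,\dots,Z_{q-1}$ are the residue classes modulo $q$.

A *move* is an $m\in\mathbb Z^\Lambda$ with $\sum_xm_x=0$. This condition expresses dipole conservation. For fixed $u$, distinct moves give distinct $u+m$ modulo constants.

The *length* $\ell(m)$ is the minimum of $\sum_i|x_i-y_i|$ over all decompositions $m=\sum_i(\mathbf 1_{x_i}-\mathbf 1_{y_i})$. It is subadditive, $\ell(-m)=\ell(m)$, and $\sum_x|m_x|\le2\ell(m)$. By the triangle inequality, an optimal decomposition with the fewest terms has $m_{x_i}>0>m_{y_i}$ for every $i$. We always use such a decomposition.

**Lemma 2.1.** *Let $g(t)=\lfloor t\rfloor\lceil t\rceil$, so that $g(t)=0$ for $|t|<1$ and $g(t)\ge|t|$ otherwise.*

*(a) Let $X\ne\emptyset$. A configuration with $\operatorname{osc}_Xu<1$ agrees on $X$ with a ground state, up to a constant. Up to constants, the ground states have at most $|X|$ different restrictions to $X$.*

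*(b) $\mathcal E(u)=\frac14\sum_{x\ne y}b(x-y)\,g(u_x-u_y)$, and the zeros of $\mathcal E$ are the $q$ ground states. Every positive value of $\mathcal E$ is at least $cF(q)$. If $L\ge2q$, some positive value is at most $CF(q)$.*

*(c) If $m\neq0$ is a move, then $\operatorname{osc}_{\operatorname{supp}m}(u^a+m)>1$. If moreover $u^a+m$ is a configuration, then $\mathcal E(u^a+m)\ge c\,\ell(m)^{-\alpha}$.*

*(d) For each move $m$ we have $D(m)\le C\ell(m)^2$ and*

$$
D(u+m)-D(u)=D(m)+\sum_{x\in\operatorname{supp}m}\ \sum_{z\in\Lambda}G_m(x,z)(u_z-u_x),
$$

*with coefficients satisfying $|G_m(x,z)|\le C\ell(m)^{\alpha+2}F_1(|z-x|)$.*

*Proof.* (a) Take the representative with $u_x\in\mathbb Z-\rho x$ and write $\max_Xu=a/q$. Then $u=u^a$ on $X$. As $a$ runs around $\mathbb Z/q\mathbb Z$, the restriction of $u^a$ changes only when $Z_a$ meets $X$.

(b) For fixed $r$, the numbers $t_x=u_{x+r}-u_x$ lie in $\mathbb Z-\rho r$ and sum to zero. On this coset $t^2-g(t)$ is affine, so $\sum_x(t_x^2-g(t_x))$ does not depend on $u$. Hence $D$ differs from $\frac14\sum b\,g$ by a constant. The latter sum is nonnegative and vanishes exactly when $\operatorname{osc}_\Lambda u<1$, that is, at the ground states.

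Suppose $|u_x-u_y|<1$ whenever $|x-y|\le q$. Then the integers $u_{x+q}-u_x$ vanish, and so $\operatorname{osc}_\Lambda u<1$. This gives the lower bound. For the upper bound, take $z\in Z_a$. The configuration $u^a+\mathbf 1_z$ has energy $\frac12\sum_{y\in Z_a\setminus\{z\}}b(z-y)\le CF(q)$, which is positive if $L\ge2q$.

(c) There are $x,y$ with $m_x\ge1$, $m_y\le-1$ and $|x-y|\le\ell(m)$. Since $|u^a_x-u^a_y|<1$, the values of $u^a+m$ at $x$ and $y$ differ by more than one. Apply (b).

(d) Write $D(u)=\frac12\langle u,Bu\rangle$, where $B$ is symmetric and annihilates constants. The difference is $D(m)+\langle Bm,u\rangle$. By (2.2),

$$
|B(\mathbf 1_w-\mathbf 1_{w+1})(z)|\le CF_1(|z-w|).
$$

Summing along a shortest arc from $x_i$ to $y_i$ gives

$$
|B(\mathbf 1_{x_i}-\mathbf 1_{y_i})(z)|\le C|x_i-y_i|^{\alpha+2}F_1(|z-x_i|).
$$

Put $G_m(x,\cdot)=\sum_{i:x_i=x}B(\mathbf 1_{x_i}-\mathbf 1_{y_i})$. This function has sum zero, so $u_z$ may be replaced by $u_z-u_x$. The bound on $D(m)$ follows from $\|B\|\le C$. ∎

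## 3. Interactions and the stability theorem

A move $m$ changes $n_x$ by $m_{x+1}-m_x$. If all these numbers lie in $\{0,\pm1\}$, let $\Gamma_m$ be the corresponding product of creation and annihilation operators, in some fixed order. Otherwise put $\Gamma_m=0$. Let $\chi_m(u)$ be the indicator that $u+m$ is a configuration. Then $\Gamma_m|u\rangle=\pm\chi_m(u)|u+m\rangle$, and $\Gamma_m$ commutes with $\mathsf C$.

A *monomial* is a quadruple $\tau=(X,s,m,f)$ consisting of:

- a move $m$;
- a nonempty set $X\subset\Lambda$, not necessarily an arc, containing $\operatorname{supp}m$ and its neighbours;
- an integer $s\ge\max(|X|,2\ell(m))$;
- a function $f=\chi_mf$ of the configuration, depending only on the differences $u_x-u_y$ with $x,y\in X$.

It represents the operator $\Gamma_mf$. We use two norms for its coefficient:

$$
|f|_\infty=\max_u|f(u)|,\qquad |f|_*=\max_u\frac{|f(u)|}{s+\operatorname{osc}_Xu}\le|f|_\infty .
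$$

Monomials with disjoint sets $X$ commute. In general, $\Gamma_m\Gamma_{m'}$ equals $\Gamma_{m+m'}$ times a $\{0,\pm1\}$-valued function of the occupation numbers involved. So the product of two monomials is a monomial $(X\cup X',s+s',m+m',f'')$ with $|f''(u)|\le|f(u+m')f'(u)|$. Since $\operatorname{osc}_\Lambda m'\le s'$,

$$
|f''|_\infty\le|f|_\infty|f'|_\infty,\qquad |f''|_*\le\min\big(|f|_*|f'|_\infty,\ |f|_\infty|f'|_*\big).\tag{3.1}
$$

An *interaction* $\Phi$ is a countable family of monomials, with repetitions allowed, which is permuted by conjugation with $\mathsf S$. The same letter denotes the sum of its operators, and interactions are added by taking the union of the families. For $1\le\mu\le2$, put

$$
\|\Phi\|_\mu=\frac1L\sum_{\tau\in\Phi}s^4e^{\mu s}|f|_\infty+\sup_{R\ge0}\frac1{LF(R)}\sum_{\tau\in\Phi:\ \operatorname{diam}X\ge R}s^4e^{\mu s}|f|_* .
$$

The operator norm of $\Phi$ is at most $L\|\Phi\|_\mu$.

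Any family of monomials can be *averaged* into an interaction: replace each monomial by its $L$ translates, each divided by $L$. This does not change the sums above. For an interaction and a translation-invariant quantity $c_\tau\ge0$, we have

$$
\sum_{\tau:\ x\in X_\tau}c_\tau=\frac1L\sum_\tau|X_\tau|\,c_\tau\qquad(x\in\Lambda).\tag{3.2}
$$

**Theorem 3.** *There is $\eta_*>0$, depending only on $\alpha$ and $C_0$, with the following property. Let $V$ be an interaction whose operator is self-adjoint, with $\|V\|_2\le\eta\le\eta_*$. Then there are $E\in\mathbb R$ and a unitary $U$, commuting with $\mathsf S$ and $\mathsf C$, such that*

$$
(1-\sqrt\eta)\,\mathcal E\le U(\mathcal E+V)U^*-E\le(1+\sqrt\eta)\,\mathcal E,
$$

*and (1.4) holds with $\varepsilon=\sqrt\eta$.*

In particular, the theorem covers every sufficiently weak translation-invariant finite-range perturbation that conserves charge and dipole moment, at all densities simultaneously. The proof occupies the rest of this section and Sections 4–6.

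**Lemma 3.1.** *Let $1\le\mu-\delta<\mu\le2$. The commutators $[\Phi,\Psi]$ and $[\mathcal E,\Phi]$ are represented by interactions satisfying*

$$
\|[\Phi,\Psi]\|_{\mu-\delta}\le C\delta^{-1}\|\Phi\|_\mu\|\Psi\|_\mu,\qquad \|[\mathcal E,\Phi]\|_{\mu-\delta}\le C\delta^{-C}\|\Phi\|_\mu .
$$

*Proof.* Represent $[\Phi,\Psi]$ by the products $\tau\tau'$ and $-\tau'\tau$ with $X\cap X'\ne\emptyset$. By (3.2),

$$
\frac1L\sum_{X\cap X'\neq\emptyset}c_\tau c'_{\tau'}\le\Big(\frac1L\sum_\tau s\,c_\tau\Big)\Big(\frac1L\sum_{\tau'}s'c'_{\tau'}\Big).
$$

Also $(s+s')^4e^{-\delta(s+s')}\le8\delta^{-1}s^3s'^3$. With (3.1), this bounds the first part of the norm. If $\operatorname{diam}(X\cup X')\ge R$, one of the two sets has diameter at least $R/2$. Use $|\cdot|_*$ for that factor and $|\cdot|_\infty$ for the other, together with $F(R/2)\le CF(R)$.

By Lemma 2.1(d), $[\mathcal E,\Gamma_mf]$ is the sum of $(X,s,m,D(m)f)$ and the monomials $(X\cup\{z\},s+1,m,f')$ with $f'=G_m(x,z)(u_z-u_x)f$. Since $|u_z-u_x|\le|z-x|$,

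$$
|f'|_\infty\le Cs^{\alpha+2}F(|z-x|)|f|_\infty,
$$

$$
|f'|_*\le Cs^{\alpha+2}\min\big(F(|z-x|)|f|_*,\ F_1(|z-x|)|f|_\infty\big).
$$

The first bound is summable in $z$. If $\operatorname{diam}(X\cup\{z\})\ge R$, then $\operatorname{diam}X\ge R/2$ or $|z-x|\ge R/2$. Use the first or the second entry of the minimum respectively, and sum over $z$ by (2.1). The factor $e^{-\delta s}$ absorbs the powers of $s$. ∎

## 4. Normal interactions are relatively bounded

Call an interaction *normal* if every $\Omega_a$ is an eigenvector of its operator.

**Lemma 4.1.** *Let $W$ be normal, with $\|W\|_\mu\le\theta$. Then $W=E+\widetilde W$ as operators, where $E$ is a scalar and $\widetilde W$ is an interaction with the following properties.*

*(i) Each monomial of $\widetilde W$ has $f(u)=0$ whenever $\operatorname{osc}_Xu<1$.*

*(ii) For all $x$ and $R\ge0$,*

$$
\sum_{\tau\in\widetilde W:\ x\in X,\ \operatorname{diam}X\ge R}s\,e^{\mu s}|f|_*\le C\theta F(R).
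$$

*(iii) For every configuration $u$, $\ \sum_{\tau\in\widetilde W}e^{\mu s}|f(u)|\le C_1\theta\,\mathcal E(u)$, where $C_1$ depends only on $\alpha$ and $C_0$.*

*If $W$ is self-adjoint, then $\pm(W-E)\le C_1\theta\,\mathcal E$.*

*Proof.* For $\tau=(X,s,m,f)\in W$ and $0\le k<q$, let $\Delta_{\tau,k}=f(u^{k+1})-f(u^k)$. These numbers sum to zero, are bounded by $4s|f|_*$, and vanish unless $Z_k$ meets $X$. For each of the at most $s$ classes meeting $X$, choose $z_{\tau,k}\in Z_k\cap X$. Define

$$
h_\tau(u)=f(u^0)+\sum_k\Delta_{\tau,k}\,(u-u^0)_{z_{\tau,k}} .
$$

This affine function depends only on differences in $X$, and $|h_\tau|_*\le6s^2|f|_*$. It agrees with $f$ on every ground state, because $u^a-u^0=\sum_{k<a}\mathbf 1_{Z_k}$ for $0\le a<q$. By Lemma 2.1(a), the monomial

$$
(X,\ s,\ m,\ \chi_m\cdot(f-h_\tau))\tag{4.1}
$$

satisfies (i). It remains to treat $\sum_\tau\Gamma_{m_\tau}h_\tau$.

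The terms with $m=0$ sum to a function $E+\sum_x\beta_xu_x$ with $\sum_x\beta_x=0$. Its average over translations is the constant $E$.

Now fix $m\neq0$. By normality, $\sum_{\tau:m_\tau=m}f_\tau$ vanishes on all ground states. Hence the sums of $f_\tau(u^0)$ and of $\Delta_{\tau,k}$ over these $\tau$ vanish. Fix $t\in\operatorname{supp}m$, and let $y_k$ be a point of $Z_k$ nearest to $t$. Since $u^0$ is constant on $Z_k$,

$$
\sum_{\tau:m_\tau=m}h_\tau(u)=\sum_{\tau:m_\tau=m}\ \sum_k\Delta_{\tau,k}\,(u_{z_{\tau,k}}-u_{y_k}).
$$

We represent the corresponding operator by the monomials

$$
\big(X\cup\{y_k\},\ s+1,\ m,\ \chi_m\Delta_{\tau,k}\,(u_{z_{\tau,k}}-u_{y_k})\big).\tag{4.2}
$$

They satisfy (i), because $u_{z_{\tau,k}}-u_{y_k}$ is an integer. Their $|\cdot|_*$ norms are at most $4s|f|_*$. Their diameters are at most $2\operatorname{diam}X$, because $t\in X$ and $|y_k-t|\le|z_{\tau,k}-t|$.

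Let $\widetilde W$ be the average of the family (4.1)–(4.2). The operator $W$ is translation invariant, so $W=E+\widetilde W$. The bounds above give

$$
\frac1L\sum_{\tau\in\widetilde W:\ \operatorname{diam}X\ge R}s^2e^{\mu s}|f|_*\le C\theta F(R),
$$

and (ii) follows from (3.2).

By (i), each monomial of $\widetilde W$ satisfies $|f(u)|\le2s|f|_*\sum_{x,y\in X}g(u_x-u_y)$. Applying (ii) with $R=|x-y|$, we obtain

$$
\sum_{\tau\in\widetilde W}e^{\mu s}|f(u)|\le C\theta\sum_{x\neq y}F(|x-y|)\,g(u_x-u_y).
$$

Lemma 2.1(b) now gives (iii). Finally, if $W$ is self-adjoint then so is $\widetilde W$, and

$$
|\langle\psi,\widetilde W\psi\rangle|\le\sum_u|\psi(u)|^2\sum_{u'}|\langle u'|\widetilde W|u\rangle|\le C_1\theta\,\langle\psi,\mathcal E\psi\rangle.\qquad∎
$$

## 5. The homological equation

Fix $K\ge2$. Call a move *allowed* if $0<\ell(m)\le K$. Let $\Pi_a$ be the projection onto the span of the configurations $u^a+m$ with $m$ allowed. Put $\theta_0=\min(1,1/(4C_1))$.

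**Proposition 5.1.** *Let $1\le\mu-\delta<\mu\le2$. Let $W$ be normal with $\|W\|_\mu\le\theta_0$, and let $\|V\|_\mu<\infty$. There is an interaction $A$, with $A^*=-A$ as operators, such that*

$$
\Pi_a\big(V+[A,\mathcal E+W]\big)\Omega_a=0\ \text{ for all }a,\qquad \|A\|_{\mu-\delta}\le(K/\delta)^C\|V\|_\mu .
$$

*Proof.* Write $W=E+\widetilde W$ as in Lemma 4.1. When $m$ is allowed and $u^a+m$ is a configuration, put

$$
e_a(m)=\mathcal E(u^a+m)\ge cK^{-\alpha}.\tag{5.1}
$$

**Step 1: solving the equation on each ground state.** Let $T_a=\mathcal E^{-1}\Pi_a$. By Lemma 4.1(iii), $\widetilde WT_a$ has norm at most $1/4$ on $\ell^1$ of the configurations. So the series

$$
\xi_a=\sum_{n\ge0}(-1)^nT_a(\widetilde WT_a)^nV\Omega_a\tag{5.2}
$$

converges, and $\Pi_a(\mathcal E+\widetilde W)\xi_a=\Pi_aV\Omega_a$. If $A\Omega_a=\xi_a$, then $[A,\mathcal E+W]\Omega_a=-(\mathcal E+\widetilde W)\xi_a$. It therefore suffices to construct one interaction $A$, of the stated norm, with $A\Omega_a=\xi_a$ for every $a$.

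**Step 2: a bound with the maximum over $a$ inside the sum.** Let $m_0$ be allowed. A *chain* from $m_0$ is a sequence $\tau_1,\dots,\tau_n$ in $\widetilde W$, with $n\ge0$, such that for each $j$ the move $m_j=m_{j-1}+m_{\tau_j}$ is allowed and $X_{\tau_j}$ meets $\operatorname{supp}m_{j-1}$. Its *weight* is

$$
\max_a\ \prod_{j=1}^n\frac{e^{\mu s_{\tau_j}}\,|f_{\tau_j}(u^a+m_{j-1})|}{e_a(m_{j-1})}.\tag{5.3}
$$

A factor is read as zero if $u^a+m_{j-1}$ is not a configuration. Weights are submultiplicative under concatenation. We claim that

$$
\text{the total weight of all chains from }m_0\text{ is at most }CK^{\alpha+4}.\tag{5.4}
$$

For allowed $m$ we have $|\operatorname{supp}m|\le2K$ and $|f(u^a+m)|\le CKs|f|_*$. By Lemma 4.1(ii) and (5.1), the one-step chains from $m$ with $\operatorname{diam}X_{\tau_1}\ge R$ have total weight at most

$$
CK^{\alpha+2}F(R).\tag{5.5}
$$

Put $R_0=C_2K^{\alpha+3}$, with a large constant $C_2$ to be chosen. Call a monomial *short* if its diameter is less than $R_0$, and *long* otherwise.

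Consider chains of $n\ge1$ short monomials. Let $Y$ be the $nR_0$-neighbourhood of $\operatorname{supp}m_0$, so that $|Y|\le6KnR_0$. For each such chain and $1\le j\le n$, the set $Y$ contains $X_{\tau_j}$ and the $R_0$-neighbourhood of $\operatorname{supp}m_{j-1}$.

Suppose $u^a$ and $u^{a'}$ agree on $Y$ up to a constant. Then they give the same numerators in (5.3), and the same factors are read as zero. By Lemma 2.1(d) and (2.1), the denominators differ by at most $CK^{\alpha+3}R_0^{-2}$. For large $C_2$, (5.1) shows that corresponding denominators agree within a factor of two.

By Lemma 2.1(a), the maximum in (5.3) is therefore at most $2^n$ times a sum over at most $|Y|$ values of $a$, chosen independently of the chain. For fixed $a$, sum over $\tau_n,\dots,\tau_1$ in this order. Lemma 4.1(iii) bounds the result by $4^{-n}$. So the chains consisting of short monomials have total weight at most

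$$
1+\sum_{n\ge1}6KnR_0\,2^{-n}\le13KR_0 .
$$

Split a general chain at its long monomials. By (5.5) and $F(R_0)\le R_0^{-2}$, the total weight is at most

$$
13KR_0\sum_{k\ge0}\big(CK^{\alpha+2}R_0^{-2}\cdot13KR_0\big)^k .
$$

For large $C_2$ the ratio of this series is at most $1/2$. This proves (5.4).

**Step 3: expansion in paths.** A *path* $\gamma$ consists of a monomial $\tau_0\in V$ with an allowed move $m_0$, followed by a chain $\tau_1,\dots,\tau_n$ from $m_0$. The product $\tau_n\cdots\tau_0$ is a monomial $(X_\gamma,s_\gamma,m_\gamma,f_\gamma)$, with $n+1\le s_\gamma$. Put

$$
\xi_\gamma(a)=\frac{(-1)^nf_\gamma(u^a)}{\prod_{j=0}^ne_a(m_j)},\qquad |\xi_\gamma|=\max_a|\xi_\gamma(a)|,
$$

with $\xi_\gamma(a)=0$ if $f_\gamma(u^a)=0$.

If the set $X$ of a monomial of $\widetilde W$ misses $\operatorname{supp}m$, that monomial annihilates $|u^a+m\rangle$, by Lemma 4.1(i). So expanding (5.2) gives

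$$
\xi_a=\sum_\gamma\xi_\gamma(a)\,\Gamma_{m_\gamma}\Omega_a .
$$

Consider the paths in which some $\tau_j$ has diameter at least $R$. Over these paths,

$$
\sum e^{\mu s_\gamma}|\xi_\gamma|\le LK^C\|V\|_\mu F(R).
$$

To see this, bound the last denominator by (5.1) and use $|f_{\tau_0}(u^a)|\le2s_{\tau_0}|f_{\tau_0}|_*$. If $j=0$, apply (5.4) and the definition of $\|V\|_\mu$. If $j\geq1$, apply (5.5) to $\tau_j$ and (5.4) to the chains before and after it.

Each set $X_{\tau_j}$ with $j\ge1$ meets an earlier one. So if $\operatorname{diam}X_\gamma\ge R$, some $\tau_j$ has diameter at least $R/s_\gamma$. By (2.1), for every $s\ge1$ and $R\ge0$,

$$
\sum_{\gamma:\ s_\gamma=s,\ \operatorname{diam}X_\gamma\ge R}e^{\mu s}|\xi_\gamma|\le LK^Cs^\alpha\,\|V\|_\mu F(R).\tag{5.6}
$$

**Step 4: dependence on the ground state.** Fix a path $\gamma$, write $X,s,m$ for $X_\gamma,s_\gamma,m_\gamma$, and put $\Delta_k=\xi_\gamma(k+1)-\xi_\gamma(k)$ for $0\le k<q$. We claim that

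$$
|\Delta_k|\le K^Cs\,|\xi_\gamma|\sum_{z\in Z_k}F_1(\operatorname{dist}(z,X)).\tag{5.7}
$$

This is trivial if $Z_k$ meets $X$. Otherwise $f_\gamma(u^{k+1})=f_\gamma(u^k)$, and we may assume that this value is nonzero. Lemma 2.1(d) gives

$$
|e_{k+1}(m_j)-e_k(m_j)|\le CK^{\alpha+3}\sum_{z\in Z_k}F_1(\operatorname{dist}(z,X)).
$$

The ratio $\xi_\gamma(k+1)/\xi_\gamma(k)$ is positive, so

$$
|\Delta_k|\le|\xi_\gamma|\sum_{j=0}^n\Big|\log\frac{e_{k+1}(m_j)}{e_k(m_j)}\Big|.
$$

Together with (5.1), this proves (5.7).

Let $z_k$ be a point of $Z_k$ nearest to $X$. The classes $Z_k$ are disjoint, so (5.7) and (2.1) give

$$
\sum_{k:\ \operatorname{dist}(z_k,X)\ge R}|\Delta_k|\le K^Cs^2|\xi_\gamma|F(R)\qquad(R\ge0).\tag{5.8}
$$

**Step 5: construction of $A$.** Choose $t\in X$. To the path $\gamma$ associate the monomial

$$
\big(X,\ s,\ m,\ \xi_\gamma(0)\,\chi_m\mathbf 1\{\operatorname{osc}_Xu<1\}\big)
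$$

and, for $0\le k<q$, the monomials

$$
\Big(X\cup\{z_k\},\ s+1,\ m,\ \Delta_k\big[(u-u^0)_{z_k}-(u-u^0)_t\big]\,\chi_m\mathbf 1\{\operatorname{osc}_{X\cup\{z_k\}}u<1\}\Big).
$$

Since $\sum_k\Delta_k=0$, their sum maps $\Omega_a$ to $\xi_\gamma(a)\Gamma_m\Omega_a$. Their adjoints annihilate every $\Omega_a$, because $\operatorname{osc}_X(u^a-m)>1$ by Lemma 2.1(c).

Let $A^+$ be the average of the family of these monomials, over all paths. Formula (5.2) is covariant under translations, so after averaging we still have $A^+\Omega_a=\xi_a$ and $(A^+)^*\Omega_a=0$. Put $A=A^+-(A^+)^*$. Here the adjoint of a monomial is a monomial with move $-m$ and the same $X$, $s$ and $|f|_\infty$.

The coefficients above have supremum norms at most $|\xi_\gamma|$ and $2|\Delta_k|$. If $\operatorname{diam}(X\cup\{z_k\})\ge R$, then $\operatorname{diam}X\ge R/2$ or $\operatorname{dist}(z_k,X)\ge R/2$. By (5.8),

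$$
\sum_{\tau\in A:\ \operatorname{diam}X_\tau\ge R}s^4e^{(\mu-\delta)s}|f|_\infty\le K^C\sum_\gamma s_\gamma^6e^{(\mu-\delta)s_\gamma}|\xi_\gamma|\Big(\mathbf 1\{\operatorname{diam}X_\gamma\ge R/2\}+F(R/2)\Big).
$$

By (5.6), the right side is at most $LK^C\|V\|_\mu F(R)\sum_{s\ge1}s^{\alpha+6}e^{-\delta s}$. This bounds both parts of $\|A\|_{\mu-\delta}$. ∎

## 6. Proof of Theorem 3

**One step.** Suppose $W$ and $V$ are self-adjoint, $W$ is normal, $\|W\|_\mu\le\theta_0$ and $\|V\|_\mu\le\eta$. Let $\mu-3\delta\ge1$. Take $A$ from Proposition 5.1 and put $\Psi=V+[A,\mathcal E+W]$.

Split $\Psi=\Psi^{\le}+\Psi^{>}$ according to whether a monomial has $\ell(m)\le K$ or $\ell(m)>K$. Both parts are self-adjoint, since $\ell(-m)=\ell(m)$. By Proposition 5.1, $\Psi^\le$ is normal. We have

$$
e^A(\mathcal E+W+V)e^{-A}=\mathcal E+W'+V',
$$

where

$$
W'=W+\Psi^\le,\qquad V'=\Psi^>+\sum_{j\ge1}\Big(\frac{\operatorname{ad}_A^jV}{j!}+\frac{\operatorname{ad}_A^j[A,\mathcal E+W]}{(j+1)!}\Big).
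$$

Proposition 5.1 and Lemma 3.1 bound the $\|\cdot\|_{\mu-2\delta}$ norms of $A$, $[A,\mathcal E+W]$ and $\Psi$ by $(K/\delta)^C\eta$. The monomials of $\Psi^>$ have $s>K$, so

$$
\|\Psi^>\|_{\mu-3\delta}\le e^{-\delta K}\|\Psi\|_{\mu-2\delta}.
$$

Applying Lemma 3.1 $j$ times, each time with loss $\delta/j$, gives

$$
\|\operatorname{ad}_A^j\Phi\|_{\mu-3\delta}\le\big(Cj\delta^{-1}\|A\|_{\mu-2\delta}\big)^j\,\|\Phi\|_{\mu-2\delta}.
$$

Since $j^j\le e^jj!$, there is a constant $C_3$ with the following property. If $M=(K/\delta)^{C_3}$ and $M\eta\le1$, then

$$
\|A\|_{\mu-3\delta}+\|\Psi^\le\|_{\mu-3\delta}\le M\eta,\qquad \|V'\|_{\mu-3\delta}\le M\eta\,(e^{-\delta K}+\eta).\tag{6.1}
$$

**Iteration.** Start with $W_0=0$, $V_0=V$ and $\mu_0=2$. Put

$$
\delta_n=2^{-n}/6,\qquad \mu_{n+1}=\mu_n-3\delta_n>1,\qquad \eta_n=\eta^{(3/2)^n},\qquad K_n=\delta_n^{-1}\log(1/\eta_n).
$$

Then $K_n/\delta_n=36\cdot6^n\log(1/\eta)$. If $\eta_*$ is small, it follows that $M_n=(K_n/\delta_n)^{C_3}\le\eta_n^{-1/4}$ for all $n$. By induction, (6.1) gives

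$$
\|V_n\|_{\mu_n}\le\eta_n,\qquad \|A_n\|_1\le\eta_n^{3/4},\qquad \|W_n\|_{\mu_n}\le\sum_{k<n}\eta_k^{3/4}\le2\eta^{3/4}\le\theta_0 .
$$

The products $e^{A_n}\cdots e^{A_0}$ converge to a unitary $U$ commuting with $\mathsf S$ and $\mathsf C$. In the limit,

$$
U(\mathcal E+V)U^*=\mathcal E+W_\infty,
$$

where $W_\infty$ is normal and self-adjoint, and $\|W_\infty\|_1\le2\eta^{3/4}$. Lemma 4.1 gives the operator inequality once $2C_1\eta^{3/4}\le\sqrt\eta$.

**The charge estimate.** We have

$$
[N(\varphi),\Gamma_mf]=-\Big(\sum_xm_x(\varphi_x-\varphi_{x-1})\Big)\Gamma_mf .
$$

By the optimal decomposition of $m$, the scalar factor is at most $(s/2)\sum_z|\Delta^2\varphi_z|$ in modulus, where $z$ runs over the sites within distance $s/2$ of $X$. There are at most $2s^2$ such sites. Summing over translates as in (3.2) gives

$$
\|[N(\varphi),A_n]\|\le\|A_n\|_1\sum_{z\in\Lambda}|\Delta^2\varphi_z|.
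$$

Since $\|[N(\varphi),U]\|\le\sum_n\|[N(\varphi),A_n]\|$, this proves (1.4). ∎

## 7. Proof of Theorem 1

The function $F$ in (1.2) satisfies the assumptions of Section 2 with $\alpha=4$. We show that $H=\text{const}+J(\mathcal E+V)$, where $C_0$ is absolute and $\|V\|_2\le e^{-\kappa^2/4}$. All constants in this section are absolute, and $\asymp$ denotes two-sided bounds with such constants. Put $\sigma=\lambda^2/(1+\lambda)^2$, so that $J=\kappa\sigma/\pi$. Since $d\ge1$, we have $\sigma\ge c\kappa^{-2}$.

### The classical part

With $\theta_l=2\pi l/L$,

$$
H_{\rm cl}=\frac12\sum_{x\ne y}v_L(x-y)n_xn_y,\qquad v_L(r)=\frac\kappa L\sum_l\frac{1-e^{-\lambda|\theta_l|}}{|\theta_l|}\,e^{-\theta_l^2/2\kappa^2}e^{i\theta_lr},
$$

where $l=0$ is omitted if $\lambda=\infty$. Substitute $n_x=\rho+u_{x+1}-u_x$ and sum by parts. At fixed $N$ this gives

$$
H_{\rm cl}=\text{const}+\frac14\sum_{x\ne y}\Delta^2v_L(x-y)(u_x-u_y)^2 .
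$$

The terms with $|x-y|=1$ contribute a constant, because $\sum_x(n_x-\rho)^2$ is fixed. So $H_{\rm cl}-E_{\rm cl}=J\mathcal E$ if we set $b(r)=J^{-1}\Delta^2v_L(r)$ for $|r|\ge2$ and $b(\pm1)=1$.

We now verify (2.2). Let $P(x)=\frac12\log(1+\lambda^2/x^2)$, or $P(x)=-\log|x|$ if $\lambda=\infty$. Away from $\theta=0$, its Fourier transform is $\pi(1-e^{-\lambda|\theta|})/|\theta|$. Let $\psi=\Delta^2P$, which is integrable on $\mathbb R$. Let $\psi_\kappa(r)=\mathbb E\,\psi(r+Z/\kappa)$, with $Z$ a standard Gaussian. Poisson summation gives

$$
b(r)=\sigma^{-1}\sum_{k\in\mathbb Z}\psi_\kappa(r+kL)\qquad(2\le r\le L-2).\tag{7.1}
$$

We have

$$
P''(x)=\frac{\lambda^2(3x^2+\lambda^2)}{x^2(x^2+\lambda^2)^2},\qquad |P'''(x)|\le\frac{8P''(x)}{|x|},
$$

with $P''(x)=x^{-2}$ if $\lambda=\infty$. Thus $P''(x)\asymp\sigma F(|x|)$ for $|x|\ge1/2$. It follows that

$$
\psi(x)\asymp\sigma F(|x|),\qquad |\psi'(x)|\le C\sigma F_1(|x|)\qquad(|x|\ge3/2).
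$$

Also $\int_{-3}^3|\psi|\le C$, uniformly in $\lambda$. For $1\le\lambda<\infty$ this is seen by first subtracting $\log\lambda$ from $P$.

Let $r\ge2$. The event $r+Z/\kappa\in[-5/2,3/2]$ contributes at most $C\kappa e^{-\kappa^2r^2/32}$ in modulus to $\psi_\kappa(r)$ and to $\psi_\kappa(r+1)-\psi_\kappa(r)$. As $\kappa\to\infty$ this is $o(\sigma F_1(r))$, uniformly in $r$ and $d$.

On the complementary event, use the bounds on $\psi$ and $\psi'$ together with

$$
F(|x|)\le(1+|x-r|)^4F(r),\qquad F_1(|x|)\le(1+|x-r|)^5F_1(r).
$$

For the lower bound, $\psi$ is positive on this event, so we may restrict to $|Z|<\kappa/2$. For large $\kappa$ we obtain

$$
\psi_\kappa(r)\asymp\sigma F(r),\qquad |\psi_\kappa(r+1)-\psi_\kappa(r)|\le C\sigma F_1(r)\qquad(r\ge2).\tag{7.2}
$$

The function $\psi_\kappa$ is even. Since $(1+r)^2F(r)$ is nonincreasing, $\sum_kF(|r+kL|)\le CF(r)$ for $0\le r\le L/2$, where $|r+kL|$ is the ordinary absolute value. The same holds for $F_1$. So (7.1) and (7.2) imply (2.2).

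### The remaining terms

Normal ordering gives

$$
\mathcal R_{jl}^*\mathcal R_{jl}-N=\sum_{x,y}e^{i\theta_l(y-x)}c_x^*c^*_{y+j}c_yc_{x+j}.
$$

Poisson summation in $l$ then yields

$$
H-H_{\rm cl}=\sum_{j\ne0}\sum_{t\in\mathbb Z}\sum_{x\in\Lambda}w_j(t)\,c_x^*c_{x+t+j}^*c_{x+t}c_{x+j},\tag{7.3}
$$

$$
w_j(t)=\frac{\kappa\,e^{-\kappa^2j^2/2}}{8\pi^2}\int_{\mathbb R}\hat v\big(\sqrt{\kappa^2j^2+k^2}\,\big)\,e^{-k^2/2+i\kappa kt}\,dk .
$$

Shift the contour to $\operatorname{Im}k=\operatorname{sgn}(t)\kappa|j|/2$. In the strip crossed, $\operatorname{Re}(\kappa^2j^2+k^2)\ge\frac34\kappa^2j^2$. So the integrand is analytic there and $|\hat v|\le C/(\kappa|j|)$. Hence

$$
|w_j(t)|\le Ce^{-3\kappa^2j^2/8-\kappa^2|jt|/2}\le Ce^{-\kappa^2s/12},\qquad s:=4|j|(1+|t|).
$$

Each term of (7.3) is a monomial with this value of $s$. Indeed, on $\mathbb Z$ the hop from $x+j$ to $x$ changes the height by $\mathbf 1_{(x,x+j]}$ if $j>0$, and by $-\mathbf 1_{(x+j,x]}$ if $j<0$. The second hop changes it by minus the $t$-translate of this function. The image of the total change in $\Lambda$ is a move with $\ell(m)\le|jt|$. For $X$ take the image of the interval $[x-|j|-|t|,\ x+|j|+|t|+1]$. The coefficient satisfies $|f|_\infty\le|w_j(t)|$. This remains true when indices coincide or wind around the ring.

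Therefore $V=J^{-1}(H-H_{\rm cl})$ is an interaction. Since $J\ge c/\kappa$, for large $\kappa$ we have

$$
\|V\|_2\le C\kappa\sum_{j\ne0}\sum_ts^8e^{(2-\kappa^2/12)s}\le e^{-\kappa^2/4}.
$$

Theorem 3 now gives (1.3) and (1.4).

### Consequences

The comparison of excitation energies follows from the min–max principle. Part (a) follows from (1.3) and Lemma 2.1(b).

For (b) we use [SX, Propositions 6.2 and 6.3, Lemma 6.5]. In the frame constructed there, the matrix of a translation-invariant pair interaction is independent of the boundary phases $(\theta_x,\theta_y)$. The transition maps of the $N$-particle bundle are $e^{iN\theta_y/L}\mathsf S$ and $\mathsf C$, and the $\Omega_a$ span a subbundle of rank $q$ and Chern number $p$. Since $U^*$ commutes with the transition maps, it carries this subbundle isomorphically onto the ground-state bundle.

For (c), consider the sums $n_x+\dots+n_{x+q'-1}$ in the state $\Omega_a$. They differ from $q'\rho=p'\pm1/L$ by less than one, and their total over $x$ is $p'L\pm1$. So exactly one of them, at a site $x_a$, equals $p'\pm1$, and all the others equal $p'$. Thus $Q(\varphi)\Omega_a=\pm\Omega_a/q'$.

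Up to a constant, $Q(\varphi)=N(\bar\varphi)$, where $\bar\varphi$ is a moving average of $\varphi$. Since $\sum|\Delta^2\bar\varphi|\le\sum|\Delta^2\varphi|=4/R$, the claim follows from (1.4). ∎

## 8. Proof of Theorem 2

For $d<\infty$, the kernel $v_L$ is the periodization of $v(r)=(\kappa/\pi)\,\mathbb E\,P(r+Z/\kappa)$. This function is positive and summable. By (7.2) it is strictly convex on $\{1,2,\dots\}$, and hence decreasing there.

For such potentials the classical result is as follows ([BB, Au]; see [SX, Theorem 1.2 and Proposition A.3]). The measure $e_{\rm cl}''$ is finite, and

$$
e_{\rm cl}''=\sum_{p/q\in(0,1)}\Big(q\sum_{k\ge1}k\,\Delta^2v(kq)\Big)\delta_{p/q},\tag{8.1}
$$

where the sum is over reduced fractions.

**The thermodynamic limit.** By (7.3), $H$ is the periodization of a fixed, absolutely summable, particle-conserving interaction on $\mathbb Z$. Restrict this interaction to $n$ consecutive sites, and let $e_n$ be the convex envelope of its ground energy per site, as a function of the density.

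Cut the ring into blocks of length $n$ and discard all terms not contained in a block. This changes $H$ in norm by at most $L\,o_n(1)+O(n)$, where $o_n(1)\to0$ as $n\to\infty$. The decoupled problem is a minimization over the particle numbers of the blocks, and its value is $Le_n(N/L)+O_n(1)$. Hence

$$
\limsup_{L\to\infty}\max_N|E/L-e_n(N/L)|\le o_n(1).
$$

So $e_n$ converges uniformly to a continuous convex function $e$, and $E/L\to e(\rho)$. The same argument applies to $H_{\rm cl}$.

**Comparison of second differences.** Fix a rational $\rho=p/q\in(0,1)$, and let $L\to\infty$ through even multiples of $q$, with $N=\rho L$. Let $N_I$ be the number of particles in one half $I$ of the ring. For $|t|\le\min(\rho,1-\rho)$ put

$$
\omega(t)=e(\rho+t)+e(\rho-t)-2e(\rho),
$$

and define $\omega_{\rm cl}$ from $e_{\rm cl}$ in the same way. Applying the block decomposition to each half gives, for every $\zeta\in\mathbb R$,

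$$
\frac2L\min\operatorname{spec}(H-E-\zeta N_I)\longrightarrow\min_t\big[\omega(t)-\zeta(\rho+t)\big].
$$

The same holds with $(1\pm\varepsilon)(H_{\rm cl}-E_{\rm cl})$ in place of $H-E$ and $(1\pm\varepsilon)\omega_{\rm cl}$ in place of $\omega$.

By (1.4), $\|UN_IU^*-N_I\|\le4\varepsilon$, independently of $L$. So (1.3) implies

$$
\min_t\big[(1-\varepsilon)\omega_{\rm cl}(t)-\zeta t\big]\le\min_t\big[\omega(t)-\zeta t\big]\le\min_t\big[(1+\varepsilon)\omega_{\rm cl}(t)-\zeta t\big]
$$

for all $\zeta$. The functions $\omega$ and $\omega_{\rm cl}$ are continuous and convex, so Legendre duality gives

$$
(1-\varepsilon)\omega_{\rm cl}\le\omega\le(1+\varepsilon)\omega_{\rm cl}.
$$

By continuity this extends to irrational $\rho$. Thus $e-(1-\varepsilon)e_{\rm cl}$ and $(1+\varepsilon)e_{\rm cl}-e$ are continuous and midpoint convex, hence convex. This is the asserted inequality between measures.

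**The staircase.** By (8.1), $e''$ is finite and purely atomic, with atoms exactly at the rationals. In particular $e$ is strictly convex, so the minimizing density is unique and continuous in $\zeta$. It rises from $0$ to $1$ on the interval $[e'(0+),e'(1-)]$, whose length is the total mass of $e''$. Its plateau at $p/q$ has width $e''(\{p/q\})$, which is within a factor $1\pm\varepsilon$ of the corresponding atom in (8.1). These widths sum to the length of the interval, so the staircase is complete. ∎
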